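\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cf}{\operatorname{cf}}
\newcommand{\sat}{\operatorname{sat}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\Clop}{\operatorname{Clop}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Rosenthal's conjecture for injective Banach spaces]{Large operators on Stonean spaces and Rosenthal's conjecture for injective Banach spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

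\begin{abstract}
    A conjecture of Rosenthal from 1970 asserts that an infinite-dimensional injective Banach space $X$ of density $\alpha$ contains $\ell_1(\alpha)$.  We prove it for every $\alpha$ under the generalized continuum hypothesis.  In ZFC we prove it for every regular $\alpha$, inaccessible cardinals included, and for every $\alpha<\aleph_{\omega_2}$.  In all these cases $X$ contains a complemented copy of $C(G_\alpha)$, where $G_\alpha$ is the Gleason cover of the Cantor cube of weight $\alpha$.  Thus, under GCH, there is a smallest injective space of each possible density, and the dual of an injective space is determined up to isomorphism by the density of the space.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{sec:intro}

An old group of problems in the isomorphic theory of injective Banach spaces asks how much of the structure of such a space is forced by its density character.  These problems go back to Rosenthal~\cite[Section~6, Problem~7]{Ros70a}.  Let $X$ be an infinite-dimensional injective space of density $\alpha$.  Must $\alpha^{\aleph_0}=\alpha$?  Must $X$ contain $\ell_1(\alpha)$?  Must $X^*$ be isomorphic to
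\[
    \Lambda_\alpha=\Bigl(\bigoplus_{2^\alpha}L_1(\{-1,1\}^\alpha)\Bigr)_{\ell_1}\,?
\]
We refer to a positive answer to the second question as \emph{Rosenthal's conjecture}.

The $1$-injective spaces are the spaces $C(K)$ with $K$ Stonean.  For them the conjecture follows from the theorem of Balcar and Fran\v{e}k that an infinite complete Boolean algebra has an independent subset of full cardinality~\cite{BF82}.  For general injective spaces, Argyros proved $\alpha^{\aleph_0}=\alpha$ under GCH~\cite{Arg80a}, and Haydon classified the injective biduals~\cite{Hay78}.  Nonseparable copies of $\ell_1$ in injective and related spaces are studied in~\cite{Hay77,Arg80b,Arg82,ABZ84}.

Let $G_\beta$ be the Gleason cover of $\{-1,1\}^\beta$.  The space $C(G_\beta)$ is $1$-injective, contains $\ell_1(\beta)$, and has density $\beta^{\aleph_0}$.  Our main result answers the questions above under GCH, in a stronger form.

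\begin{thm*}
    Assume GCH, and let $X$ be an infinite-dimensional injective Banach space of density $\alpha$.
    \begin{enumerate}
        \item[(1)] $X$ contains a complemented copy of $C(G_\alpha)$, and hence a copy of $\ell_1(\alpha)$.
        \item[(2)] $X^*$ is isomorphic to $\Lambda_\alpha$.
        \item[(3)] Every injective space of density at most $\alpha$ is a quotient of $X$.
    \end{enumerate}
\end{thm*}

Only a local consequence of GCH is needed, and only at singular densities.  Consider the condition
\begin{equation}\label{eq:star}\tag{$*$}
    \alpha\text{ is regular, or }2^\chi<\cf\alpha\text{ for every infinite $\chi$ with }\chi^+<\cf\alpha .
\end{equation}
It holds for all $\alpha$ under GCH.  In ZFC it holds when $\alpha$ is regular, when $\cf\alpha$ is strongly inaccessible, and when $\cf\alpha\leq\omega_1$.  In particular it holds for all $\alpha<\aleph_{\omega_2}$.

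\begin{thm*}
    Let $X$ be an infinite-dimensional injective Banach space of density $\alpha$.  Then $\alpha^{\aleph_0}=\alpha$, and $X$ contains $C(G_\beta)$ for every infinite $\beta<\alpha$.  If $\alpha$ satisfies \eqref{eq:star}, then \textup{(1)--(3)} hold.
\end{thm*}

Both statements follow from Theorem~\ref{thm:l1} and Corollary~\ref{cor:final}.  We do not obtain the full conjecture in ZFC.  The case left open is that of a singular $\alpha$ with $\chi^+<\cf\alpha\leq2^\chi$ for some infinite $\chi$.  The step from $\ell_1$ to the Gleason space needs no hypothesis on the continuum function.

\begin{thm*}
    Let $\beta$ be a cardinal of uncountable cofinality.  An injective Banach space contains $\ell_1(\beta)$ if and only if it contains $C(G_\beta)$.
\end{thm*}

This is Theorem~\ref{thm:gleason}.

The classical way to find $\ell_1(\alpha)$ in a subspace of $C(K)$ is to extract an independent subfamily from a separated family, using a chain condition on $K$; see~\cite{Hay77,CN82}.  This works when $\alpha$ is regular and large relative to the chain condition, and we claim no novelty for that case.  It breaks down when $\cf\alpha$ is not a precaliber of $K$.  GCH does not prevent this.  It can happen when $\cf\alpha$ equals the saturation of $K$, as Suslin algebras show, and when $\cf\alpha$ is the successor of a singular cardinal~\cite{AT82}.  In a complete Boolean algebra one can then glue elements along a maximal antichain.  A projection from $C(K)$ onto $X$ need not respect such gluing, so the Balcar--Fran\v{e}k theorem does not pass directly to $X$.

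We work with the projection itself.  The operators with small range form a band, and removing the small part of the projection leaves a positive operator $E$ with $E\leq E^2$.  This inequality yields large disjoint families of clopen sets along which gluing is possible with uniform constants.  Independent families of different sizes are then made compatible by a saturated ultraproduct, by a diagonal argument, or, at an inaccessible cardinal, by an operator version of the disjoint refinement theorem of Balcar and Vojt\'a\v{s}~\cite{BV77}.

Section~\ref{sec:prelims} records the results that we quote.  Section~\ref{sec:large} introduces the band decomposition, and Section~\ref{sec:systems} constructs the disjoint families.  The extraction arguments are in Section~\ref{sec:reflection}.  We embed $\ell_1(\alpha)$ in Section~\ref{sec:l1} and treat Gleason spaces and duals in Section~\ref{sec:gleason}.

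\section{Preliminaries}\label{sec:prelims}

Banach spaces are real, operators are bounded and linear, and ``contains'' means ``contains an isomorphic copy of''.  A space $X$ is \textbf{injective} if every operator into $X$ extends to every superspace of its domain.

A \textbf{Stonean} space is an extremally disconnected compact Hausdorff space.  If $K$ is Stonean, then $C(K)$ is injective and the algebra $\Clop(K)$ of clopen sets is complete.  We write $\bigvee$ for its supremum, the closure of the union.  By Sikorski's theorem, homomorphisms into a complete Boolean algebra extend to larger Boolean algebras.  Every compact space $F$ has a \textbf{Gleason cover}: a Stonean space mapping continuously onto $F$ so that each of its nonempty open sets contains the preimage of a nonempty open subset of $F$.

The \textbf{saturation} $\sat K$ is the least cardinal $\kappa$ such that $K$ has no disjoint family of $\kappa$ nonempty open sets.  It is unchanged by passing to the Gleason cover.  For infinite Stonean $K$ it is regular and uncountable, by the Erd\H{o}s--Tarski theorem.  See~\cite{Kop89} for these Boolean facts.

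Suprema and infima in $C(L)$ are taken in the lattice sense.  So if a supremum exceeds a number on a nonempty clopen set, then one of the functions exceeds that number at some point of the set.

\begin{fact}[{\cite[Chapter~1]{AB06}}]\label{fact:lattice}
    Let $H$ and $L$ be Stonean.  The operators $C(H)\to C(L)$ form a Dedekind complete vector lattice, so every band has a band projection, and band projections commute.  Moreover:
    \begin{enumerate}
        \item[(a)] $|T|f=\sup\{Tg:|g|\leq f\}$ for $f\geq0$, and $\|T\|=\||T|1\|$;
        \item[(b)] suprema of bounded upward directed families are computed separately on each $f\geq0$;
        \item[(c)] $(S\wedge T)1=\inf\{S1_{H\setminus W}+T1_W:W\in\Clop(H)\}$ for $S,T\geq0$;
        \item[(d)] if $V\in\Clop(H)$ and $T^Vf=T(1_Vf)$, then $T\mapsto T^V$ is a band projection.
    \end{enumerate}
\end{fact}

\begin{fact}[{\cite{Ros70b}}]\label{fact:rosenthal}
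    \leavevmode
    \begin{enumerate}
        \item[(a)] Let $(p_s)_{s\in I}$ be a bounded family of positive finitely additive measures on the power set of an infinite set $I$, and let $\delta>0$.  There is $J\subseteq I$ with $|J|=|I|$ and $p_s(J\setminus\{s\})<\delta$ for all $s\in J$.
        \item[(b)] Every infinite-dimensional injective space contains $\ell_\infty$.
    \end{enumerate}
\end{fact}

We also use that $\ell_\infty(\theta)$ contains $\ell_1(2^\theta)$ for infinite $\theta$, by Hausdorff's theorem on independent families.

\begin{fact}[{\cite[Theorem~5.20]{Jec03}}]\label{fact:exp}
    Let $\mu,\theta$ be infinite cardinals with $\nu^\theta<\mu$ for all $\nu<\mu$.  Then $\mu^\theta=\mu$ if $\cf\mu>\theta$, and $\mu^\theta=\mu^{\cf\mu}$ otherwise.
\end{fact}

\begin{fact}[{Keisler, Kunen; \cite[Theorems~6.1.4 and~6.1.8]{CK90}}]\label{fact:good}
    On every infinite cardinal $\theta$ there is an ultrafilter such that all ultraproducts by it of structures in a countable language are $\theta^+$-saturated.
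\end{fact}

\begin{fact}[{\cite{Haj61}}]\label{fact:hajnal}
    Let $\beta\geq\omega_2$ be a cardinal, and let $S(\gamma)\subseteq\beta$ be countable for each $\gamma<\beta$.  There is $\Gamma\subseteq\beta$ of cardinality $\beta$ with $\gamma'\notin S(\gamma)$ for all distinct $\gamma,\gamma'\in\Gamma$.
\end{fact}

\begin{lemma}\label{lem:cc}
    Let $\kappa$ be regular and uncountable, and let $L$ be Stonean with $\sat L\leq\kappa$.
    \begin{enumerate}
        \item[(a)] Every nonempty bounded subset of $C(L)$ has a subset of size less than $\kappa$ with the same supremum.
        \item[(b)] If $u_\xi\in C(L)$ for $\xi<\kappa$ and $\sup_{t}\sum_\xi u_\xi(t)^2<\infty$, then some $u_\xi$ is zero.
    \end{enumerate}
\end{lemma}

\begin{proof}
    For (a), take for each $n$ a maximal disjoint family of nonempty clopen sets on each of which one member of the set is within $1/n$ of the supremum.  Its union is dense, so the members used suffice.

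    If (b) fails, then for some $\delta>0$ there are $\kappa$ indices with $\{|u_\xi|>\delta\}\neq\varnothing$.  Each point lies in boundedly many of these open sets.  So every nonempty open set has a nonempty open subset meeting only finitely many of them: intersect it with as many as possible.  A maximal disjoint family of such subsets has dense union and fewer than $\kappa$ members, a contradiction.
\end{proof}

\section{Large operators}\label{sec:large}

For an operator $T$, let $d(T)$ be the least cardinality of a dense subset of its range.  Thus $d(T)<2$ means that $T=0$.

\begin{definition}
    Let $\kappa$ be regular and uncountable.  An infinite cardinal $\lambda$ is \textbf{$\kappa$-tame} if $\cf\lambda\geq\kappa$ and $\nu^\theta<\lambda$ for all $\nu<\lambda$ and $\theta<\kappa$.  If $\lambda$ is $\kappa$-tame or $\lambda=2$, an operator $T$ is \textbf{$\lambda$-small} if $d(T)<\lambda$.
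\end{definition}

The $\lambda$-small operators are closed under sums and under composition with arbitrary operators.  For tame $\lambda$, an operator is $\lambda$-small exactly when its range has fewer than $\lambda$ elements.

\begin{proposition}\label{prop:band}
    Let $H,L$ be Stonean with $\sat L\leq\kappa$, and let $\lambda$ be $\kappa$-tame or $2$.  The $\lambda$-small operators $C(H)\to C(L)$ form a band.
\end{proposition}

\begin{proof}
    We may assume that $\lambda$ is tame.  Let $R$ be small.  By Lemma~\ref{lem:cc}(a) there are $g_j$ in the unit ball, for $j\in J$ with $|J|<\kappa$, such that $\sup_jRg_j=|R|1$.  If $0\leq f\leq1$, then $|R|(1-f)\geq R((1-f)g_j)$, so
    \[
        0\leq|R|f-R(fg_j)\leq|R|1-Rg_j.
    \]
    Hence $|R|f=\sup_jR(fg_j)$.  This leaves at most $|\ran R|^{|J|}<\lambda$ values for $|R|f$, so $|R|$ is small.

    Next let $|S|\leq R$ with $R$ small, and suppose that $S$ is not small.  We choose $h_\xi$ in the unit ball, for $\xi<\kappa$, with $Sh_\xi\neq0$ and $R(h_\xi h_\eta)=0$ for $\eta<\xi$.  This is possible because the linear map $f\mapsto(R(fh_\eta))_{\eta<\xi}$ has fewer than $\lambda$ values, so its kernel is not contained in that of $S$.  For each $t\in L$, the $h_\xi$ are orthogonal in $L_2(R^*\delta_t)$, and $|S^*\delta_t|\leq R^*\delta_t$.  Bessel's inequality gives $\sum_\xi(Sh_\xi)(t)^2\leq\|R\|^2$, contrary to Lemma~\ref{lem:cc}(b).  So the small operators form an order ideal.

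    Finally let $R$ be the supremum of an upward directed family of small operators $R_i\geq0$.  By Lemma~\ref{lem:cc}(a) there is a directed subfamily, indexed by $J$ with $|J|<\kappa$, such that $\sup_{i\in J}R_i1=R1$.  A positive operator vanishing at $1$ is zero, so $Rf=\sup_{i\in J}R_if$ for all $f\geq0$.  Since $\cf\lambda\geq\kappa$, the cardinal $\nu=\sup_{i\in J}|\ran R_i|$ is less than $\lambda$.  As $\nu^{|J|}<\lambda$, the operator $R$ is small.
\end{proof}

Write $T=T_{<\lambda}+T_{\geq\lambda}$ for the decomposition along this band, and put
\[
    E_\lambda(T)=|T_{\geq\lambda}|.
\]
This positive operator decreases as $\lambda$ increases, and
\begin{equation}\label{eq:lower}
    E_\lambda(T)\leq|T-R|\qquad\text{for every $\lambda$-small }R.
\end{equation}
By Fact~\ref{fact:lattice}(d), $E_\lambda(T^V)1=E_\lambda(T)1_V$, and this function is nonzero exactly when $d(T^V)\geq\lambda$.

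From now until the end of Section~\ref{sec:l1}, fix an infinite-dimensional injective space $X$ of density $\alpha$.  By Fact~\ref{fact:rosenthal}(b), $\alpha\geq2^{\aleph_0}$.  For an uncountable cardinal $\kappa$, let $\mu(\kappa)$ be the least cardinal $\mu$ such that $\mu^\theta\geq\alpha$ for some $\theta<\kappa$.  Then $2\leq\mu(\kappa)\leq\alpha$, and $\mu(\kappa)$ is nonincreasing in $\kappa$.

\begin{definition}
    A \textbf{presentation} is an operator $A:C(K)\to C(K)$, with $K$ infinite and Stonean, which factors through $X$ and satisfies
    \[
        d(A)=\alpha\qquad\text{and}\qquad d(A^2-A)<\mu(\sat K).
    \]
\end{definition}

A projection from some $\ell_\infty(\Gamma)$ onto a copy of $X$ is a presentation.  We fix the least value $\kappa$ of $\sat K$ over all presentations.  We put $\mu=\mu(\kappa)$, say \textbf{tame} for $\kappa$-tame, and call a presentation \textbf{minimal} if $\sat K=\kappa$.

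\begin{lemma}\label{lem:normal}
    Let $A$ be a minimal presentation on $C(K)$.  Let $\lambda\leq\mu$ be tame or $2$, with $d(A^2-A)<\lambda$.
    \begin{enumerate}
        \item[(a)] The operator $E=E_\lambda(A)$ satisfies $E\leq E^2$ and $\|E\|\geq1$.
        \item[(b)] There is a minimal presentation $A'$ on some $C(K')$, with $d(A'^2-A')<\lambda$, such that for every nonempty clopen $V\subseteq K'$ there is a clopen $W\subseteq K$ with $d(A'^V)\geq d(A^W)\geq\lambda$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Write $\equiv$ for equality modulo $\lambda$-small operators, and put $B=A_{\geq\lambda}$.  Since $B^2\equiv A^2\equiv A$, inequality \eqref{eq:lower} gives $E\leq|B^2|\leq E^2$.  Since $d(A)\geq\lambda$, we have $E\neq0$, and (a) follows.

    For (b), let $F$ be the closed set of $y\in K$ such that $B^W\neq0$ for every clopen $W\ni y$.  By compactness, $B$ vanishes on the functions that vanish on $F$.  So it induces an operator $\bar B:C(F)\to C(K)$.  Every nonempty open subset of $F$ supports a norm-one function with nonzero image under $\bar B$, and disjointly supported norm-one functions $f_\xi$ satisfy $\sum_\xi|\bar Bf_\xi|\leq\|\bar B\|$.  Hence $\sat F\leq\kappa$ by Lemma~\ref{lem:cc}(b).

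    Let $K'$ be the Gleason cover of $F$, and let $Q:C(K)\to C(K')$ be the homomorphism induced by $K'\to F\subseteq K$.  Extend $\bar B$ to $B':C(K')\to C(K)$, so that $B'Q=B$.  Put $A'=QAB'$.  It factors through $X$, and
    \[
        A'^2=QABAB'\equiv A',\qquad B'A'Q=BAB\equiv A.
    \]
    The second relation gives $d(A')=\alpha$, so $K'$ is infinite.  Also $\lambda\leq\mu\leq\mu(\sat K')$.  Thus $A'$ is a presentation, and $\sat K'=\kappa$ by the choice of $\kappa$.

    Given $V$, choose a clopen $W\subseteq K$ which meets $F$ and has $Q1_W\leq1_V$.  Then $B^W\neq0$, so $d(A^W)\geq\lambda$.  Finally $B'A'^VQ^W=(B'A'Q)^W\equiv A^W$, so $d(A'^V)\geq d(A^W)$.
\end{proof}

We call a minimal presentation $A$ \textbf{$\lambda$-normal} if $d(A^2-A)<\lambda$ and $d(A^V)\geq\lambda$ for all nonempty clopen $V$.  The presentation $A'$ above is $\lambda$-normal.

\begin{lemma}\label{lem:arith}
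    Suppose that $\mu>2$.
    \begin{enumerate}
        \item[(a)] $\nu^\theta<\mu$ for all $\nu<\mu$ and $\theta<\kappa$.
        \item[(b)] If $\cf\mu<\kappa$, then $\mu^{\cf\mu}\geq\alpha$.  If $\cf\mu\geq\kappa$, then $\mu=\alpha$ and $\alpha$ is tame.
        \item[(c)] $2^{<\kappa}<\mu$, unless $\kappa$ is a limit cardinal and $\cf\mu=\kappa$.
        \item[(d)] If $\mu$ is a limit cardinal and $2^{<\kappa}<\mu$, then the regular tame cardinals above $\kappa$ are cofinal in $\mu$.
    \end{enumerate}
\end{lemma}

\begin{proof}
    Part (a) follows from the minimality of $\mu$, and (b) from (a) and Fact~\ref{fact:exp}.  Part (c) holds because $2^\theta$ is less than $\mu$ and nondecreasing in $\theta<\kappa$.

    For (d), let $2^{<\kappa}<\nu<\mu$.  For infinite $\theta<\kappa$, the least $\chi$ with $\chi^\theta\geq\nu$ is nonincreasing in $\theta$, so it has a constant value $\chi$ from some point on.  For such $\theta$ we have $\nu^\theta=\chi^\theta$, and $\sigma^\theta<\chi$ for all $\sigma<\chi$.  By Fact~\ref{fact:exp}, $\nu^\theta\in\{\chi,\chi^{\cf\chi}\}$.  So $\nu^\theta$ is eventually equal to some $\nu'<\mu$, and $(\nu')^+$ is tame.
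\end{proof}

\section{Disjoint systems}\label{sec:systems}

In this section and the next, $H$ and $L$ are Stonean, $\sat L\leq\kappa$, and $T:C(H)\to C(L)$ is an operator.

\begin{definition}
    Let $\eps>0$, and let each $\lambda_s$, $s\in I$, be tame or $2$.  An \textbf{$\eps$-system} for $T$ \textbf{of weights $\lambda_s$} consists of disjoint clopen sets $V_s\subseteq H$ and nonempty clopen sets $b_s\subseteq L$ such that, on $b_s$,
    \[
        E_{\lambda_s}(T)1_{V_s}>4\eps\qquad\text{and}\qquad|T|1_{\bigvee_{r\neq s}V_r}<\eps/2.
    \]
\end{definition}

Suppose that $f_s$ lies in the unit ball and is supported in $V_s$.  There is a unique $f\in C(H)$ which equals $f_s$ on each $V_s$ and vanishes off $\bigvee_sV_s$.  We say that $f$ is obtained by \textbf{gluing}.  For an $\eps$-system,
\begin{equation}\label{eq:glue}
    |Tf-Tf_s|<\eps/2\qquad\text{on }b_s.
\end{equation}
We may choose $f_s$ with $Tf_s>4\eps$ at some point of $b_s$.  Gluing scalar multiples of these functions shows that $T$ is an isomorphism on a copy of $\ell_\infty(I)$.

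\begin{lemma}\label{lem:thin}
    Let $(V_s)_{s\in I}$ be an infinite disjoint family of clopen sets with $\|E_{\lambda_s}(T)1_{V_s}\|>4\eps$.  Then a subfamily of cardinality $|I|$ is part of an $\eps$-system of weights $\lambda_s$.
\end{lemma}

\begin{proof}
    Choose $t_s$ with $(E_{\lambda_s}(T)1_{V_s})(t_s)>4\eps$.  Apply Fact~\ref{fact:rosenthal}(a) to $p_s(J)=(|T|1_{\bigvee_{r\in J}V_r})(t_s)$, and let $b_s$ be a small clopen neighbourhood of $t_s$.
\end{proof}

At countable cofinality, a uniform lower bound as in Lemma~\ref{lem:thin} cannot be obtained by counting.  The next two results supply it.

\begin{lemma}\label{lem:omega}
    Let $A$ be a minimal presentation on $C(K)$, and let $\lambda_0\leq\lambda_1\leq\cdots\leq\mu$ be tame with $d(A^2-A)<\lambda_0$.  There are disjoint clopen sets $W_n$ with $\|E_{\lambda_n}(A)1_{W_n}\|>1/2$.
\end{lemma}

\begin{proof}
    The operators $E_n=E_{\lambda_n}(A)$ decrease and have norm at least $1$.  So there is $t_0\in K$ with $(E_n1)(t_0)\geq1$ for all $n$.  Let $p=E_0^*\delta_{t_0}$.  Suppose that $W_k$ has been chosen for $k<n$, and that their union $U$ has $p(U)<1/4$.  Then $E_n1_{K\setminus U}>3/4$ on a clopen neighbourhood $c$ of $t_0$.    The rank-one operator $f\mapsto p(f)1$ is $\lambda_n$-small, hence disjoint from $E_n$.  By Fact~\ref{fact:lattice}(c), there are a clopen $W$ and a point $t\in c$ with
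    \[
        (E_n1_{K\setminus W})(t)+p(W)<1/4-p(U).
    \]
    Put $W_n=W\setminus U$.  Then $(E_n1_{W_n})(t)>1/2$ and $p(U\cup W_n)<1/4$.
\end{proof}

The first step in the next proof adapts James's blocking argument for $c_0$~\cite{Jam64}.

\begin{proposition}\label{prop:systems}
    Let $A$ be a $\lambda$-normal presentation, and let $\theta<\kappa$ be infinite, with $\theta>\omega$ if $\lambda=2$.  For some $\eps>0$, the operator $A$ has an $\eps$-system of cardinality $\theta$ and constant weight $\lambda$.
\end{proposition}

\begin{proof}
    Put $E=E_\lambda(A)$ and $C=\|E\|\geq1$.  By Lemma~\ref{lem:thin}, we need only $\theta$ disjoint clopen sets $V$ with $\|E1_V\|$ bounded away from zero.  If $\cf\theta>\omega$, they exist because $\theta<\sat K$ and $E1_V\neq0$ for all $V\neq\varnothing$.  If $\theta=\omega$, use Lemma~\ref{lem:omega}.  So suppose that $\theta$ is the supremum of a strictly increasing sequence of regular uncountable cardinals $\theta_n$.

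    \emph{Step 1: for each $n$ there are $\theta_n$ disjoint clopen sets $V$ with $\|E1_V\|>\eps_0:=1/(64C)$.}  Take disjoint nonempty clopen sets $V_s$, $s<\theta_n$.  For $\xi<\theta_n$, let $M_\xi$ be the supremum of the norms of finite sums of the functions $E1_{V_s}$ with distinct indices $s\geq\xi$.  Then $M=\inf_\xi M_\xi>0$.  Work above a $\xi$ with $M_\xi<2M$, and choose $\theta_n$ successive finite sums of norm greater than $M/2$.  Dividing by $M$ and using $E\leq E^2$, we get functions $v_s\geq0$, $s<\theta_n$, with
    \[
        \|v_s\|>1/2,\qquad\sum_sv_s\leq2,\qquad v_s\leq Ev_s.
    \]
    Let $U_s$ be the closure of $\{v_s>1/(4C)\}$.  Since $v_s\leq2\cdot1_{U_s}+1/(4C)$, we have $\|E1_{U_s}\|>1/8$.  No point lies in more than $N=\lfloor8C\rfloor$ of the $U_s$.  For $1\leq k\leq N$ define recursively
    \[
        U_s^k=U_s\setminus\Bigl(\bigcup_{l<k}U_s^l\cup\bigvee_{r<s}U_r^k\Bigr).
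    \]
    These $N$ sets cover $U_s$.  Otherwise some point of $U_s$ would lie in $U^1_{r_1}\cap\dots\cap U^N_{r_N}$ with $r_k<s$, and the $r_k$ would be distinct.  So for one value of $k$, there are $\theta_n$ of the disjoint sets $U_s^k$ with $\|E1_{U_s^k}\|>\eps_0$.

    \emph{Step 2: combining the families.}  For each set $V$ in one of these families, fix $t_V$ with $(E1_V)(t_V)>\eps_0$.  Given $\eta>0$, divide the first family into finitely many, but more than $C/\eta$, subfamilies of full cardinality.  Let $Z_1,Z_2,\dots$ be their suprema.  For each $V$ in a later family, some $k$ has $(E1_{Z_k})(t_V)<\eta$.  After passing to infinitely many of the later families, and to subfamilies of full cardinality, we may take $k$ independent of $V$.  Keep the $k$th part of the first family, and subtract $Z_k$ from all later sets.

    Repeat this for the successive surviving families, with $\eta=\eps_0/4,\eps_0/8,\dots$.  Each family is altered only finitely often.  We are left with $\theta$ disjoint sets satisfying $\|E1_V\|>\eps_0/2$.
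\end{proof}

When $\kappa$ is strongly inaccessible, we can also prescribe where the sets $b_s$ lie.  For the identity operator this is a form of disjoint refinement~\cite{BV77}.  The extra difficulty here is that a measure $|A|^*\delta_t$ can charge the supremum of a family of null sets.

\begin{proposition}\label{prop:refine}
    Let $\kappa$ be strongly inaccessible, and let $A$ be a $\lambda$-normal presentation on $C(K)$.  There are $\eps>0$ and a nonempty clopen $b\subseteq K$ with the following property.  For every $\theta<\kappa$ and all nonempty clopen sets $c_r\subseteq b$, $r<\theta$, there is an $\eps$-system $(V_r,b_r)_{r<\theta}$ for $A$ of constant weight $\lambda$ with $b_r\subseteq c_r$.
\end{proposition}

\begin{proof}
    Put $E=E_\lambda(A)$.  We first find $b$ and $\eps$ such that
    \begin{equation}\label{eq:hered}
        \parbox{0.8\textwidth}{for every nonempty clopen $c\subseteq b$ and every $\sigma<\kappa$, there are $\sigma$ disjoint clopen sets $V$ with $\|1_cE1_V\|>8\eps$.}
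    \end{equation}
    If there were none, then for each $n$ we could choose a maximal disjoint family of nonempty clopen sets $c$, each with a bound $\sigma(c,n)<\kappa$ on the sizes of disjoint families of sets $V$ satisfying $\|1_cE1_V\|>1/n$.  Every nonempty $V$ satisfies this inequality for one of these pairs $(c,n)$.  The sum of all the bounds would then be a cardinal below $\kappa$ bounding every disjoint family in $K$.  This is impossible, as $\kappa=\sat K$ is a limit cardinal.

    Put $\delta=\eps/4$ and fix an integer $N>\|A\|/\delta$.

    \emph{Step 1.}  Let $(e_r)_{r<\zeta}$ be nonempty clopen subsets of $b$, where $\zeta<\kappa$ is an ordinal.  We find disjoint clopen sets $W_r$ and nonempty clopen sets $e'_r\subseteq e_r$ such that
    \begin{equation}\label{eq:first}
        E1_{W_r}>4\eps\quad\text{and}\quad|A|1_{\bigvee_{q<r}W_q}<\delta\qquad\text{on }e'_r.
    \end{equation}
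    We make one attempt for each function $f:\zeta\to N$; there are fewer than $\kappa$ of these.  At stage $r$ we define the value $h(r)$ of a function $h:\zeta\to N$, and sets $W_{r,f}$ and $e_{r,f}$ for all $f$ extending $h{\restriction}(r+1)$.  The inductive hypothesis is that the sets $W_{q,f}$, for $q<r$ and $f\supseteq h{\restriction}r$, are pairwise disjoint.

    For $k<N$, let $U_k$ be the supremum of those among these sets for which $f(r)=k$.  The $U_k$ are disjoint.  So for some $k$ we have $|A|1_{U_k}<\delta$ on a nonempty clopen $c\subseteq e_r$.  Put $h(r)=k$.  By \eqref{eq:hered}, for the functions $f\supseteq h{\restriction}(r+1)$ there are disjoint clopen sets $V_f$ and nonempty clopen sets $e_{r,f}\subseteq c$ with $E1_{V_f}>8\eps$ on $e_{r,f}$.  Put $W_{r,f}=V_f\setminus U_k$.  The hypothesis is preserved, also at limit stages.  Since $E\leq|A|$, the sets $W_r=W_{r,h}$ and $e'_r=e_{r,h}$ satisfy \eqref{eq:first}.

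    \emph{Step 2.}  It remains to control the later sets.  Choose infinite regular cardinals $\sigma_r<\kappa$ with $\sigma_r>\theta+\sum_{q<r}\sigma_q$.  Apply Step~1 to the sequence in which $c_r$ is repeated $\sigma_r$ times, indexed lexicographically by the pairs $(r,i)$ with $i<\sigma_r$.  Pick $t_{r,i}\in e'_{r,i}$.

    For each $(r,i)$ there is $g_{r,i}\in\prod_{q>r}\sigma_q$ such that
    \[
        \bigl(|A|1_{\bigvee_{q>r}W_{q,g(q)}}\bigr)(t_{r,i})<\delta\qquad\text{whenever }g\geq g_{r,i}.
    \]
    Otherwise there would be $N$ counterexamples $g$, increasing strictly at every coordinate.  They would give $N$ disjoint sets of $|A|^*\delta_{t_{r,i}}$-measure at least $\delta$.

    Put $g(q)=\sup\{g_{r,i}(q):r<q,\ i<\sigma_r\}<\sigma_q$.  Take $V_r=W_{r,g(r)}$, and let $b_r\subseteq e'_{r,g(r)}$ be a small clopen neighbourhood of $t_{r,g(r)}$.
\end{proof}

\section{Reflection to complete subalgebras}\label{sec:reflection}

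Both results of this section use the following observation.  Let $\lambda>\kappa$ be regular and tame, and assign to each clopen $a\subseteq L$ a family $\cC(a)$ of fewer than $\lambda$ clopen sets.  Then any given clopen set belongs to a complete subalgebra $\bbA$ of $\Clop(L)$ such that $|\bbA|<\lambda$ and $\cC(a)\subseteq\bbA$ for all $a\in\bbA$.  Indeed, close $\kappa$ times under $\cC$, complements, and suprema of fewer than $\kappa$ sets.  The sizes stay below $\lambda$.  The union is complete because every supremum in $\Clop(L)$ is the supremum of a subfamily of size less than $\kappa$.

For a nonempty clopen set $c$, write $\hat c$ for the least member of $\bbA$ containing it.  Every nonempty member of $\bbA$ contained in $\hat c$ meets $c$.

\begin{definition}
    The operator $T$ \textbf{$(\eps,\lambda)$-splits} a nonempty clopen set $a\subseteq L$ if, for every family $\cC$ of fewer than $\lambda$ nonempty clopen subsets of $a$, there is $f$ in the unit ball such that $Tf$ takes a value greater than $\eps$ and a value less than $-\eps$ on each member of $\cC$.
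\end{definition}

In this case a recursion gives functions $f_\xi$, $\xi<\lambda$, in the unit ball which are \textbf{$\eps$-independent on $a$}.  This means that, for finitely many distinct indices $\xi$ and any signs $\sigma_\xi$, some point of $a$ satisfies all the inequalities $\sigma_\xi Tf_\xi\geq\eps$.  Such a family spans a copy of $\ell_1(\lambda)$ on which $T$ is an isomorphism.  If $T$ factors through $X$, then $X$ contains $\ell_1(\lambda)$.

\begin{proposition}\label{prop:split}
    Let $\lambda>\kappa$ be regular and tame, and suppose that $E_\lambda(T)1>4\eps$ on a nonempty clopen set $c$.  Then $T$ $(\eps,\lambda)$-splits some nonempty clopen subset of $c$.
\end{proposition}

\begin{proof}
    Suppose not.  Let $a\subseteq c$ be nonempty and clopen, and let $s$ be rational.  There is a family $\cC(a,s)$ of fewer than $\lambda$ nonempty clopen subsets of $a$ such that no $Tf$ with $\|f\|\leq1$ takes values above $s+\eps$ and below $s-\eps$ on every member.  For otherwise, given any family, we could choose such an $f$ for it.  We could then choose such an $f'$ for the family obtained by replacing each member with two nonempty clopen subsets, on which $Tf>s+\eps$ and $Tf<s-\eps$ respectively.  The function $(f-f')/2$ would witness that $T$ splits $a$.

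    Take a complete subalgebra $\bbA\ni c$ of size less than $\lambda$ which is closed under all the $\cC(a,s)$.  Sikorski's theorem gives a retraction of $\Clop(L)$ onto $\bbA$.  It induces a unital homomorphism $\Pi$ of $C(L)$ onto the closed span of $\{1_a:a\in\bbA\}$, with $\Pi^2=\Pi$.  Since $\Pi T$ is $\lambda$-small, \eqref{eq:lower} gives $|T-\Pi T|1>4\eps$ on $c$.  So there are $y=Tg$ with $\|g\|\leq1$ and a nonempty clopen $c_1\subseteq c$ on which $y-\Pi y>4\eps$.

    Choose a nonempty $a\in\bbA$ with $a\subseteq\hat c_1\subseteq c$, and a rational $s$, such that $|\Pi y+2\eps-s|<\eps$ on $a$.  Let $a'\in\bbA$ be a nonempty subset of $a$.  It meets $c_1$, and there $y>s+\eps$.  Also, $y-\Pi y$ vanishes somewhere on $a'$.  Otherwise $1_{a'}$ would be a multiple of $y-\Pi y$ in $C(L)$, whereas $\Pi$ fixes $1_{a'}$ and annihilates $y-\Pi y$.  At such a point $y<s-\eps$.  This contradicts $\cC(a,s)\subseteq\bbA$.
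\end{proof}

The next lemma is a form of the standard precaliber argument; compare~\cite{CN82}.

\begin{lemma}\label{lem:root}
    Let $\lambda>\kappa$ be regular and tame, let $\tau\geq\lambda$ be regular, and let $(a_\xi)_{\xi<\tau}$ be nonempty clopen subsets of $L$.  There is a nonempty clopen set $u$ such that, for every family $\cC$ of fewer than $\lambda$ nonempty clopen subsets of $u$, there are arbitrarily large $\xi<\tau$ for which $a_\xi$ meets every member of $\cC$.
\end{lemma}

\begin{proof}
    Otherwise each nonempty $u$ has a counterexample $\cC(u)$, valid above some $\xi(u)<\tau$.  Take $\bbA$ of size less than $\lambda$ closed under $\cC$, and take $\xi<\tau$ above $\xi(u)$ for all nonempty $u\in\bbA$.  For $u=\hat a_\xi$, the set $a_\xi$ meets every member of $\cC(u)$, a contradiction.
\end{proof}

\section{Embedding \texorpdfstring{$\ell_1(\alpha)$}{l1(alpha)}}\label{sec:l1}

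\begin{theorem}\label{thm:l1}
    Let $X$ be an infinite-dimensional injective space of density $\alpha$.  Then $\alpha^{\aleph_0}=\alpha$, and $X$ contains $\ell_1(\beta)$ for all $\beta<\alpha$.  If $\alpha$ satisfies \eqref{eq:star}, then $X$ contains $\ell_1(\alpha)$.
\end{theorem}

We keep the cardinals $\kappa$ and $\mu$ of Section~\ref{sec:large}, and first treat the cases in which $\alpha$ is reached by exponentiation.

\begin{proposition}\label{prop:power}
    If $\mu=2$ or $\cf\mu<\kappa$, then $X$ contains $\ell_1(\alpha)$, and $\alpha=\mu^\theta$ for an infinite $\theta$.
\end{proposition}

\begin{proof}
    It is enough to embed $\ell_1(\mu^\theta)$ for an infinite $\theta$ with $\mu^\theta\geq\alpha$.

    If $\mu=2$, take $\theta<\kappa$ with $2^\theta\geq\alpha$.  Then $X$ contains $\ell_\infty(\theta)$, and hence $\ell_1(2^\theta)$.  For $\theta=\omega$ this is Fact~\ref{fact:rosenthal}(b).  For $\theta>\omega$, apply Proposition~\ref{prop:systems} to a $2$-normal presentation.

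    Now let $\mu>2$ and $\theta=\cf\mu<\kappa$, so that $\mu^\theta\geq\alpha$.  Let $A$ be a minimal presentation on $C(K)$.  By Lemma~\ref{lem:arith}, there is an increasing sequence $(\lambda_i)_{i<\theta}$ of regular tame cardinals, cofinal in $\mu$, with $\lambda_0>\kappa$ and $\lambda_0>d(A^2-A)$.  We claim that there are an operator $T:C(H)\to C(L)$ factoring through $X$, with $\sat L\leq\kappa$, a set $I\subseteq\theta$ of cardinality $\theta$, and an $\eps$-system $(V_i,b_i)_{i\in I}$ for $T$ of weights $\lambda_i$.

    For $\theta=\omega$ this follows from Lemmas~\ref{lem:omega} and~\ref{lem:thin}.  For $\theta>\omega$, it suffices by counting and Lemma~\ref{lem:thin} to find $T$ and disjoint $V_i$ with $d(T^{V_i})\geq\lambda_i$.  Put $A_i=A_{<\lambda_i}$.  There are two possibilities.

    Suppose first that there is $j$ with $d(AA_i)<\lambda_j$ for all $i$.  If $d(A^W)<\mu$, then $A^W=A_i^W$ for some $i$, and so
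    \[
        A^W=(A-A^2)^W+(AA_i)^W
    \]
    is $\lambda_j$-small.  Thus Lemma~\ref{lem:normal}(b), applied with $\lambda_j$, gives a minimal presentation $T$ with $d(T^V)\geq\mu$ for all $V\neq\varnothing$.  Any $\theta$ disjoint nonempty clopen sets will do.

    Otherwise choose recursively $i\leq j(i)<k(i)<\theta$, with $j(i)>k(i')$ for $i'<i$, such that $d(AA_{k(i)})\geq\lambda_{j(i)}$.  Put $D_i=A_{k(i)}-A_{j(i)}$.  These are disjoint components of $A$, so $\sum_i|D_i|\leq|A|$.  Since $AA_{j(i)}$ is $\lambda_{j(i)}$-small, $d(AD_i)\geq\lambda_i$.  Let $H$ be the \v{C}ech--Stone compactification of the disjoint union of $\theta$ copies $V_i$ of $K$.  The map $(f_i)\mapsto\sum_iD_if_i$ is bounded on the finitely supported families, so it extends to an operator $D:C(H)\to C(K)$.  Put $T=AD$.  This proves the claim.

    By Proposition~\ref{prop:split}, applied to $T^{V_i}$, there are functions $f_{i,\xi}$, $\xi<\lambda_i$, which are supported in $V_i$ and $\eps$-independent on $b_i$.  The set $P=\prod_{i<\theta}\lambda_i$ has cardinality $\mu^\theta$.  For $r<\theta$, the set $P_r=\{g{\restriction}r:g\in P\}$ has cardinality less than $\mu$.  Choose distinct $i(r)\in I$ and injections $e_r:P_r\to\lambda_{i(r)}$.  For $g\in P$, obtain $f_g$ by gluing the functions $f_{i(r),e_r(g\restriction r)}$.

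    Finitely many distinct members of $P$ have distinct restrictions to some $r$.  By \eqref{eq:glue} on $b_{i(r)}$, the family $(f_g)_{g\in P}$ is therefore $(\eps/2)$-independent on $L$.
\end{proof}

By Lemma~\ref{lem:arith}(b), we may assume for the rest of the section that $\mu=\alpha$ is tame.  Fix an $\alpha$-normal presentation $A$ on $C(K)$.

\begin{lemma}\label{lem:regular}
    If $\alpha$ is regular, then $X$ contains $\ell_1(\alpha)$.  In any case $X$ contains $\ell_1(\beta)$ for all $\beta<\alpha$.
\end{lemma}

\begin{proof}
    For every regular tame $\lambda$ with $\kappa<\lambda\leq\alpha$ we have $E_\lambda(A)\neq0$.  So $X$ contains $\ell_1(\lambda)$ by Proposition~\ref{prop:split}.  This covers regular $\alpha>\kappa$.

    If $\alpha=\kappa$, then tameness makes $\kappa$ strongly inaccessible.  Take $b$ and $\eps$ from Proposition~\ref{prop:refine}.  Given fewer than $\kappa$ nonempty clopen subsets of $b$, apply that proposition to a list in which each occurs twice.  Choose $f_r$ in the unit ball, supported in $V_r$, with $Af_r>4\eps$ somewhere on $b_r$.  Glue the functions $\pm f_r$, using opposite signs for the two occurrences.  By \eqref{eq:glue}, this shows that $A$ $(\eps,\kappa)$-splits $b$.

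    Let $\alpha$ be singular.  If $2^{<\kappa}<\alpha$, use the first paragraph and Lemma~\ref{lem:arith}(d).  Otherwise the cardinals $2^\theta$, $\theta<\kappa$, are cofinal in $\alpha$, and $X$ contains each $\ell_\infty(\theta)$ by Proposition~\ref{prop:systems}.
\end{proof}

Suppose now that $\alpha$ is singular and satisfies \eqref{eq:star}, and put $\tau=\cf\alpha\geq\kappa$.  If $\tau$ is a limit cardinal, it is strongly inaccessible by \eqref{eq:star}.  Hence $2^{<\kappa}<\alpha$ by Lemma~\ref{lem:arith}(c).  Fix an increasing sequence $(\lambda_\xi)_{\xi<\tau}$ of regular tame cardinals above $\tau$ which is cofinal in $\alpha$.

\begin{proposition}\label{prop:centered}
    There are $\eps>0$, an $\eps$-system $(V_s,b_s)_{s\in I}$ for $A$, and clopen sets $a(\xi,s)\subseteq b_s$, for $\xi<\tau$ and $s\in I$, such that:
    \begin{enumerate}
        \item[(a)] $A^{V_s}$ $(\eps,\lambda_\xi)$-splits $a(\xi,s)$;
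        \item[(b)] for every nonempty finite $F\subseteq\tau$ there is $s$ with $\bigcap_{\xi\in F}a(\xi,s)\neq\varnothing$.
    \end{enumerate}
\end{proposition}

\begin{proof}
    All systems in this proof have constant weight $\alpha$.  Since $E_{\lambda_\xi}(A)\geq E_\alpha(A)$, Proposition~\ref{prop:split} shows that every nonempty clopen subset of $b_s$ contains a set satisfying (a).  A set satisfying (a) for $\xi$ also satisfies it for all smaller indices.

    \emph{Case 1: $\tau=\kappa=\theta^+$.}  Take a system indexed by $\theta$ from Proposition~\ref{prop:systems}.  By Fact~\ref{fact:good}, some ultraproduct of the algebras $\Clop(b_s)$ is $\kappa$-saturated.  We construct a decreasing $\kappa$-sequence of nonzero elements in it.  At stage $\xi$, saturation gives a nonzero lower bound for the earlier elements.  Represent it with nonempty coordinates, and shrink the $s$th coordinate to a set $a(\xi,s)$ satisfying (a).  \L o\'s's theorem gives (b).

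    \emph{Case 2: $\tau=\kappa$ is strongly inaccessible.}  Take $b$ and $\eps$ from Proposition~\ref{prop:refine}.  We choose clopen sets $a(\xi)\subseteq b$ with the finite intersection property such that $A$ $(\eps/2,\lambda_\xi)$-splits $a(\xi)$.  At stage $\xi$, list $b$ and the finite intersections of the earlier sets as $(c_r)_{r<\theta}$, where $\theta<\kappa$.  Take an $\eps$-system $(W_r,c'_r)$ with $c'_r\subseteq c_r$.  Choose $a_r\subseteq c'_r$ which is $(\eps,\lambda_\xi)$-split by $A^{W_r}$, and put $a(\xi)=\bigvee_ra_r$.  This set meets every $c_r$.

    To check that it is split, consider fewer than $\lambda_\xi$ nonempty clopen subsets of $a(\xi)$.  Each meets some $a_r$.  For each $r$, split their nonempty traces on $a_r$ by a function supported in $W_r$.  Then glue and apply \eqref{eq:glue}.  The conclusion holds, with $\eps/2$ in place of $\eps$, for the one-member system consisting of $K$ and $\bigvee_\xi a(\xi)$.

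    \emph{Case 3: $\tau>\kappa$ is tame.}  Take a one-member system $(K,b)$, and choose sets $a_\xi\subseteq b$ satisfying (a).  Let $u$ be given by Lemma~\ref{lem:root} with $\lambda=\tau$.  Recursively choose $a(\xi)$ among the $a_{\xi'}$, $\xi'\geq\xi$, so that it meets $u\cap\bigcap_{\eta\in F}a(\eta)$ for every finite $F\subseteq\xi$.

    \emph{Case 4: $\tau>\kappa$ is not tame.}  By \eqref{eq:star}, $\tau=\chi^+$, where $\chi\geq\kappa$ and $2^{<\chi}=\chi$.  If $\cf\chi\geq\kappa$, then $\chi^{<\kappa}=\chi$ and $\tau$ is tame.  So $\theta=\cf\chi<\kappa$.  For $\theta\leq\nu<\chi$ we have $\cf(2^\nu)>\theta$, and hence $2^\nu<\chi$.  Choose an increasing sequence of cardinals $\nu_s\geq\kappa$, $s<\theta$, cofinal in $\chi$.  The cardinals $(2^{\nu_s})^+$ are tame and less than $\tau$.

    Take a system indexed by $\theta$, and choose sets $a_{\xi,s}\subseteq b_s$ satisfying (a).  For each $s$, let $u_s$ be given by Lemma~\ref{lem:root} for $(a_{\xi,s})_{\xi<\tau}$ and $\lambda=(2^{\nu_s})^+$.  At stage $\xi<\tau$, write $\xi$ as an increasing union of sets $Z_s$ with $|Z_s|\leq\nu_s$.  Choose $a(\xi,s)$ among the $a_{\xi',s}$, $\xi'\geq\xi$, so that it meets every nonempty set of the form
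    \[
        u_s\cap\bigcap_{\eta\in F}a(\eta,s),\qquad F\subseteq Z_s\text{ finite}.
    \]
    By induction on $\max F$, for every finite $F\subseteq\tau$ this intersection is nonempty for all sufficiently large $s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:l1}]
    A tame cardinal $\alpha$ satisfies $\alpha^{\aleph_0}=\alpha$ by Fact~\ref{fact:exp}.  In view of Proposition~\ref{prop:power} and Lemma~\ref{lem:regular}, it remains to embed $\ell_1(\alpha)$ in the situation of Proposition~\ref{prop:centered}.

    For $\gamma<\alpha$, let $\xi(\gamma)$ be least with $\gamma<\lambda_{\xi(\gamma)}$.  For each $s$ we choose $f_{\gamma,s}$ in the unit ball, supported in $V_s$, by recursion on $\gamma$.  Consider the Boolean algebra generated by all the $a(\xi,s)$ and by the closures of the sets $\{\pm Af_{\gamma',s}>\eps\}$, $\gamma'<\gamma$.  It has fewer than $\lambda_{\xi(\gamma)}$ elements.  So we can arrange that $Af_{\gamma,s}$ takes values above $\eps$ and below $-\eps$ on each of its nonempty members contained in $a(\xi(\gamma),s)$.  Obtain $f_\gamma$ by gluing the $f_{\gamma,s}$.

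    Let $\gamma_1<\dots<\gamma_n$ and signs $\sigma_1,\dots,\sigma_n$ be given.  Choose $s$ with $\bigcap_ka(\xi(\gamma_k),s)\neq\varnothing$.  Intersecting this set successively with the closures of $\{\sigma_kAf_{\gamma_k,s}>\eps\}$ leaves it nonempty.  At a point of the resulting set, \eqref{eq:glue} gives $\sigma_kAf_{\gamma_k}\geq\eps/2$ for all $k$.  Thus $(f_\gamma)_{\gamma<\alpha}$ is $(\eps/2)$-independent on $K$, and $A$ factors through $X$.
\end{proof}

\section{Gleason spaces and duals}\label{sec:gleason}

The use of free sets to separate coordinates in a Cantor cube is familiar from work on Pe\l czy\'nski's conjecture; see~\cite{Arg82,ABZ84}.

\begin{theorem}\label{thm:gleason}
    Let $\cf\beta>\omega$.  An injective space $X$ contains $\ell_1(\beta)$ if and only if it contains $C(G_\beta)$.
\end{theorem}

\begin{proof}
    The coordinate functions span $\ell_1(\beta)$ in $C(G_\beta)$.  For the converse, suppose that $X$ contains $\ell_1(\beta)$.  If $\beta\leq2^{\aleph_0}$, then $G_\beta$ is separable and $C(G_\beta)$ embeds in $\ell_\infty$.  So we may assume that $\beta\geq\omega_2$.

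    Let $m$ be Haar measure on $\Delta=\{-1,1\}^\beta$, with coordinate functions $r_\xi$.  Realize $X$ as a complemented subspace of $C(K)$ with $K$ Stonean.  Since $L_\infty(m)$ is injective, there is an operator $A:C(K)\to L_\infty(m)$ factoring through $X$, and there are $f_\xi$ in the unit ball, with $Af_\xi=r_\xi$.  Put $C=\|A\|$.  There is a signed Baire measure $\varphi$ on $\Delta\times K$ with
    \[
        \int_{e\times K}f(y)\,d\varphi(t,y)=\int_eAf\,dm,\qquad|\varphi|(e\times K)\leq Cm(e)
    \]
    for Baire sets $e\subseteq\Delta$ and $f\in C(K)$.  Let $p$ be the marginal of $|\varphi|$ on $K$.

    \emph{Step 1: a common singular set.}  For countably infinite $D\subseteq\beta$, let $\Sigma_D$ be the $\sigma$-algebra generated by the clopen rectangles $e\times W$ with $e$ depending only on the coordinates in $D$.  Among the $(m\otimes p)$-null sets in $\Sigma_D$, choose $Y_D$ of maximal $|\varphi|$-measure.  Up to $|\varphi|$-null sets, $Y_D$ increases with $D$.

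    For $I\subseteq\beta$ with $|I|<\beta$, the supremum of $|\varphi|(Y_D)$ over $D$ disjoint from $I$ is attained, and it decreases with $I$.  Since $\cf\beta>\omega$, some $I_0$ minimizes it.  All maximizing sets $D$ for $I_0$ give the same set $Y$ up to $|\varphi|$-null sets, because the union of two of them is again maximizing.  By the choice of $I_0$, we can recursively find disjoint sets $D_\gamma$, $\gamma<\beta$, with $Y_{D_\gamma}=Y$ up to $|\varphi|$-null sets.

    \emph{Step 2: approximation by rectangles.}  Fix $\gamma$, a number $\delta>0$, and a clopen $U\subseteq K$ with $p(U)<1/(128C)$.  We find a nonempty clopen $e\subseteq\Delta$ depending on $D_\gamma$, a clopen $W\subseteq K$, and $g$ in the unit ball of $C(K)$ such that
    \begin{equation}\label{eq:rect}
    \begin{aligned}
        p(W)&<\delta, & |\varphi|\bigl((e\times K)\cap(Y\triangle(\Delta\times W))\bigr)&<\delta\,m(e),\\
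        |\varphi|(e\times U)&<\frac{m(e)}{16}, & \int_{e\times W}g\,d\varphi&>\frac{m(e)}2.
    \end{aligned}
    \end{equation}
    For all $\xi$ we have $\int r_\xi(t)f_\xi(y)\,d\varphi=1$.  On $\Sigma_{D_\gamma}$, the restriction of $\varphi$ to the complement of $Y$ has a density $h\in L_1(m\otimes p)$.  Its contribution to this integral has modulus at most $\int|\int r_\xi h\,dm|\,dp$, which tends to zero as $\xi$ runs through $D_\gamma$.  So some $\xi\in D_\gamma$ has $\int_Yr_\xi f_\xi\,d\varphi>7/8$.

    Approximate $Y_{D_\gamma}$ to within $\eta<1/8$, for the measure $|\varphi|+m\otimes p$, by a clopen set $\bigcup_ee\times W_e$.  Here $e$ runs over a finite partition of $\Delta$ into cylinders over $D_\gamma$ on which $r_\xi$ is constant.  Select $e$ with probability $m(e)$, and put $W=W_e$ and $g=r_\xi(e)f_\xi$.  The quantity $m(e)^{-1}\int_{e\times W}g\,d\varphi$ is at most $C$ and has mean greater than $3/4$.  So the last inequality in \eqref{eq:rect} holds with probability greater than $1/(4C)$.  By Markov's inequality, the other three fail with total probability at most $2\eta/\delta+16p(U)$.  This is less than $1/(4C)$ for small $\eta$.

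    Apply this successively for $n\geq1$, with $\delta_n=2^{-n}/(128C)$ and with $U$ the union of the earlier sets $W$.  Call the results $e_{\gamma,n}$, $W_{\gamma,n}$ and $g_{\gamma,n}$, and put $V_{\gamma,n}=W_{\gamma,n}\setminus\bigcup_{k<n}W_{\gamma,k}$.  Fact~\ref{fact:rosenthal}(a) gives an infinite set $N_\gamma$ such that
    \[
        |\varphi|(e_{\gamma,n}\times R_{\gamma,n})<\frac{m(e_{\gamma,n})}{16}\quad(n\in N_\gamma),\qquad\text{where }R_{\gamma,n}=\bigvee_{k\in N_\gamma\setminus\{n\}}V_{\gamma,k}.
    \]

    \emph{Step 3: separating the blocks.}  Attach to $\gamma$ the $m$-densities of the marginals on $\Delta$ of the countably many measures
    \[
        1_{V_{\gamma,n}}g_{\gamma,n}\varphi,\qquad1_{R_{\gamma,n}}|\varphi|,\qquad1_{W_{\gamma,n}}|\varphi|,\qquad1_{Y\triangle(\Delta\times W_{\gamma,n})}|\varphi|.
    \]
    Together they depend on countably many coordinates.  By Fact~\ref{fact:hajnal}, there is $\Gamma\subseteq\beta$ of size $\beta$ such that, for distinct $\gamma,\gamma'\in\Gamma$, the densities attached to $\gamma$ do not depend on $D_{\gamma'}$.

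    Let $e=\bigcap_{\gamma\in\Gamma}e^\gamma$, where $e^\gamma$ is a nonempty clopen set depending on $D_\gamma$ and equals $\Delta$ for all but finitely many $\gamma$.  Then a density attached to $\gamma\in\Gamma$ has the same average over $e$ as over $e^\gamma$.

    \emph{Step 4: the embedding.}  Fix $o\in\Gamma$, and regard $G_\beta$ as the Gleason cover of $\{-1,1\}^{\Gamma\setminus\{o\}}$.  For $n\in N_o$, Sikorski's theorem gives a unital homomorphism $h_n:C(G_\beta)\to C(K)$ sending the indicator of the set where the $\gamma$th coordinate is $1$ to $1_{W_{\gamma,n}}$.  Define a contraction $T:C(G_\beta)\to C(K)$ by gluing the functions $1_{V_{o,n}}g_{o,n}h_n(f)$, $n\in N_o$.  We show that $\|ATf\|\geq\|f\|/4$.  This suffices, since $A$ factors through $X$.

    Let $\|f\|=1$ and $\eta>0$.  After replacing $f$ by $-f$ if necessary, $f>1-\eta$ on the preimage of a cylinder.  Say the cylinder prescribes the value $1$ on a finite set $F^+$ and $-1$ on a finite set $F^-$.  Then $|1-h_n(f)|\leq\eta$ on
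    \[
        Z=\bigcap_{\gamma\in F^+}W_{\gamma,n}\setminus\bigcup_{\gamma\in F^-}W_{\gamma,n}.
    \]
    Put $e=e_{o,n}\cap\bigcap_{\gamma\in F^+}e_{\gamma,n}$ and $k=1+|F^+|+|F^-|$.  The set $\Delta\times(W_{o,n}\setminus Z)$ is covered by the sets $Y\triangle(\Delta\times W_{\gamma,n})$ for $\gamma\in F^+\cup\{o\}$ and the sets $\Delta\times W_{\gamma,n}$ for $\gamma\in F^-$.  By Step~3 and \eqref{eq:rect},
    \[
        |\varphi|\bigl(e\times(W_{o,n}\setminus Z)\bigr)\leq k\delta_nm(e).
    \]
    Using Step~3 and \eqref{eq:rect} again, we obtain
    \begin{align*}
        \int_eATf\,dm&\geq\int_{e\times V_{o,n}}g_{o,n}\,d\varphi-\int_{e\times V_{o,n}}|1-h_n(f)|\,d|\varphi|-|\varphi|(e\times R_{o,n})\\
        &\geq\Bigl(\frac7{16}-C\eta-2k\delta_n-\frac1{16}\Bigr)m(e).
    \end{align*}
    This is at least $m(e)/4$ if $\eta$ is small and $n$ is then taken large.
\end{proof}

\begin{corollary}\label{cor:final}
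    Let $X$ be an infinite-dimensional injective space of density $\alpha$.  Then $X$ contains $C(G_\beta)$ for every infinite $\beta<\alpha$.  If $\alpha$ satisfies \eqref{eq:star}, and in particular if GCH holds, then:
    \begin{enumerate}
        \item[(a)] $X$ contains a complemented copy of $C(G_\alpha)$;
        \item[(b)] $X^*$ is isomorphic to $\Lambda_\alpha$;
        \item[(c)] every injective space of density at most $\alpha$ is a quotient of $X$.
    \end{enumerate}
\end{corollary}

\begin{proof}
    If $\beta<\alpha$, then $X$ contains $\ell_1(\beta^+)$ by Theorem~\ref{thm:l1}.  So it contains $C(G_{\beta^+})$, and hence $C(G_\beta)$.  Since $\alpha^{\aleph_0}=\alpha$ implies $\cf\alpha>\omega$, Theorems~\ref{thm:l1} and~\ref{thm:gleason} also give (a).  The copy is complemented because it is injective.  For (c), extend to $X$ an operator from a copy of $\ell_1(\alpha)$ onto the given injective space.

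    For (b), view $\{-1,1\}^\alpha$ as its own square.  The measures $\delta_t\otimes m$ form a family of $2^\alpha$ mutually singular copies of Haar measure $m$.  Lift each to a probability measure on $G_\alpha$.  Band projections and conditional expectations show that $\Lambda_\alpha$ is complemented in $C(G_\alpha)^*$, and hence in $X^*$ by (a).

    Conversely, $X$ is complemented in $C(B)$, where $B$ is its dual unit ball, a compact space of weight $\alpha$.  The space $C(B)^*$ is an $\ell_1$-sum of at most $2^\alpha$ spaces $L_1(p)$, with $p$ a probability measure of Maharam type at most $\alpha$.  Each $L_1(p)$ is $1$-complemented in $L_1(p\otimes m)$, which is isometric to $L_1(m)$ by Maharam's theorem.  So $X^*$ is complemented in $\Lambda_\alpha$.  Since $\Lambda_\alpha$ is isomorphic to $\ell_1(\Lambda_\alpha)$, Pe\l czy\'nski's decomposition method gives (b).
\end{proof}

\begin{thebibliography}{ABZ84}

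\bibitem[AB06]{AB06} C.~D. Aliprantis and O.~Burkinshaw, \emph{Positive operators}, Springer, 2006.

\bibitem[Arg80a]{Arg80a} S.~Argyros, \emph{On the dimension of injective Banach spaces}, Proc. Amer. Math. Soc. \textbf{78} (1980), 267--268.

\bibitem[Arg80b]{Arg80b} S.~Argyros, \emph{Weak compactness in $L^1(\lambda)$ and injective Banach spaces}, Israel J. Math. \textbf{37} (1980), 21--33.

\bibitem[Arg82]{Arg82} S.~Argyros, \emph{On nonseparable Banach spaces}, Trans. Amer. Math. Soc. \textbf{270} (1982), 193--216.

\bibitem[ABZ84]{ABZ84} S.~Argyros, J.~Bourgain and T.~Zachariades, \emph{A result on the isomorphic embeddability of $l^1(\Gamma)$}, Studia Math. \textbf{78} (1984), 77--91.

\bibitem[AT82]{AT82} S.~Argyros and A.~Tsarpalias, \emph{Calibers of compact spaces}, Trans. Amer. Math. Soc. \textbf{270} (1982), 149--162.

\bibitem[BF82]{BF82} B.~Balcar and F.~Fran\v{e}k, \emph{Independent families in complete Boolean algebras}, Trans. Amer. Math. Soc. \textbf{274} (1982), 607--618.

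\bibitem[BV77]{BV77} B.~Balcar and P.~Vojt\'a\v{s}, \emph{Refining systems on Boolean algebras}, Set theory and hierarchy theory V, Lecture Notes in Math. 619, Springer, 1977, 45--58.

\bibitem[CK90]{CK90} C.~C. Chang and H.~J. Keisler, \emph{Model theory}, third ed., North-Holland, 1990.

\bibitem[CN82]{CN82} W.~W. Comfort and S.~Negrepontis, \emph{Chain conditions in topology}, Cambridge University Press, 1982.

\bibitem[Haj61]{Haj61} A.~Hajnal, \emph{Proof of a conjecture of S.~Ruziewicz}, Fund. Math. \textbf{50} (1961), 123--128.

\bibitem[Hay77]{Hay77} R.~Haydon, \emph{On Banach spaces which contain $l^1(\tau)$ and types of measures on compact spaces}, Israel J. Math. \textbf{28} (1977), 313--324.

\bibitem[Hay78]{Hay78} R.~Haydon, \emph{On dual $L^1$-spaces and injective bidual Banach spaces}, Israel J. Math. \textbf{31} (1978), 142--152.

\bibitem[Jam64]{Jam64} R.~C. James, \emph{Uniformly non-square Banach spaces}, Ann. of Math. (2) \textbf{80} (1964), 542--550.

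\bibitem[Jec03]{Jec03} T.~Jech, \emph{Set theory}, third millennium ed., Springer, 2003.

\bibitem[Kop89]{Kop89} S.~Koppelberg, \emph{Handbook of Boolean algebras}, vol.~1, North-Holland, 1989.

\bibitem[Ros70a]{Ros70a} H.~P. Rosenthal, \emph{On injective Banach spaces and the spaces $L^\infty(\mu)$ for finite measures $\mu$}, Acta Math. \textbf{124} (1970), 205--248.

\bibitem[Ros70b]{Ros70b} H.~P. Rosenthal, \emph{On relatively disjoint families of measures, with some applications to Banach space theory}, Studia Math. \textbf{37} (1970), 13--36.

\end{thebibliography}

\end{document}
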